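\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\barQ}{{\bar{\Q}}}
\newcommand{\sK}{{{}^*\!K}}
\newcommand{\h}{{\mathfrak h}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\bY}{{\mathbf Y}}
\newcommand{\by}{{\mathbf y}}
\newcommand{\lcm}{\operatorname{lcm}}

\begin{document}

\title{A subspace theorem over abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider linear forms whose coefficients are rational functions on an
abelian variety $A$, evaluated at a varying rational point $a$. We prove that
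they satisfy the inequality of Schmidt's Subspace Theorem with a loss of only
$\epsilon h(a)$, however large the height of $a$ may be. The exceptions lie in
finitely many subspaces defined over the function field of $A$.

For rational points $P$ of an elliptic curve, it follows that the length of the
continued fraction of $x(P)$, and the number of nonzero digits of its
denominator, tend to infinity. The method also shows that for independent points
$P,Q$, almost all of the denominator of $nP+Q$ is new.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field and $S$ a finite set of its places. We normalize
absolute values so that $h(x)=\sum_v\log\|x\|_v$, with
$\|x\|_v=\max_i|x_i|_v$, is the absolute logarithmic height. Given independent
linear forms $\ell_{v,1},\dots,\ell_{v,n}$ on $K^n$ for each $v\in S$, the
Subspace Theorem of Schmidt and Schlickewei (see \cite{Sch}) states that
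\begin{equation}\label{schmidt}
\sum_{v\in S}\sum_{l=1}^n\log\frac{|\ell_{v,l}(x)|_v}{\|x\|_v}
\ge-(n+\epsilon)h(x)
\end{equation}
outside finitely many proper subspaces. We ask what remains of this when the
forms are allowed to move.

Vojta \cite{V3} and Ru and Vojta \cite{RV} treated forms of height $o(h(x))$.
Some restriction is needed. For the forms $X_1-tX_2$ and $X_2$, inequality
\eqref{schmidt} says that $t$ has no large partial quotient, and this is false
for many rational numbers $t$.

There are nevertheless families of large height which behave well. Corvaja and
Zannier \cite{CZ}, extending a theorem of Pourchet, obtained an inequality of
Thue type when $t$ is a quotient of power sums, such as $(3^m-1)/(2^m-1)$. Here
the parameter moves in a finitely generated subgroup of a torus. For a nonzero
rational function $f$ on an abelian variety $A$, Faltings \cite{Fa} proved that
$\log|f(a)|_v\ge-\epsilon h(a)$ for all $a\in A(K)$ outside a proper closed
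subset.

We show that the whole Subspace Theorem holds for forms parametrized by an
abelian variety. If $V$ is a subspace of $K(A)^N$, then for $a$ outside a proper
closed subset of $A$ it specializes to a subspace $V(a)$ of $K^N$. We write
$h(V(a))$ for the height of its Pl\"ucker vector, and $h(a)$ for the height of
$a$ in a fixed projective embedding.

\begin{thm}\label{Thm1}
Let $A/K$ be an abelian variety of positive dimension, and $V\subset K(A)^N$ a
subspace of dimension $n\ge1$. For $v\in S$ let $\ell_{v,1},\dots,\ell_{v,n}$ be
linear forms with coefficients in $K(A)$ which are independent on $V$. For every
$\epsilon>0$ there are a proper closed subset $Z\subset A$ and finitely many
proper $K(A)$-subspaces $W_i$ of $V$ such that
\begin{equation}\label{main}
\sum_{v\in S}\sum_{l=1}^n\log\frac{|\ell_{v,l}(a;x)|_v}{\|x\|_v}
\ge-nh(x)+h(V(a))-\epsilon\bigl(h(x)+h(a)\bigr)
\end{equation}
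for all $a\in A(K)\setminus Z$ and all nonzero $x\in V(a)$ outside the $W_i(a)$.
\end{thm}

The case $n=1$ is the theorem of Faltings. For $n\ge2$ the result is already of
interest on an elliptic curve $E/\Q$. Fix an integral Weierstrass equation, and
write $x(P)=U_P/B_P^2$ in lowest terms.

\begin{thm}\label{Thm2}
\begin{enumerate}
\item Let $f\in\Q(E)$ be nonconstant and $\epsilon>0$. All but finitely many
$P\in E(\Q)$ satisfy
$$
|f(P)-p/q|\ge q^{-2}e^{-\epsilon h(P)}\qquad\hbox{for all rationals $p/q\ne f(P)$.}
$$
The length of the continued fraction of $f(P)$ tends to infinity with $h(P)$.
\item Given $K$, $S$ and $t$, there are only finitely many $P\in E(\Q)$ for
which $B_P$ is a sum of at most $t$ $S$-units of $K$.
\end{enumerate}
\end{thm}

For $t=1$ the second part is the Siegel--Mahler theorem. In general it shows
that the number of nonzero digits of $B_P$, in any base, tends to infinity, and
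that an elliptic divisibility sequence contains only finitely many Fibonacci or
Mersenne numbers.

One step of the proof also bears on primitive divisors. Silverman \cite{Si1}
showed that $B_{nP}$ has a prime factor dividing no earlier term, once $n$ is
large. Verzobio \cite{Ve} extended this to $B_{nP+Q}$ for dependent points
$P,Q$. As far as we know the independent case has remained open, even assuming
the $abc$ conjecture.

\begin{thm}\label{Thm3}
Let $P,Q\in E(\Q)$ be linearly independent and put $B_n=B_{nP+Q}$, so that
$\log B_n\asymp n^2$. Then
$$
\log\gcd\bigl(B_n,\lcm(B_0,\dots,B_{n-1})\bigr)=o(n^2).
$$
Hence for all large $n$ some prime power divides $B_n$ and no earlier term. If
the $abc$ conjecture holds, there is a prime with this property.
\end{thm}

{\bf Motivation:} Inequality \eqref{main} contains Vojta's Main Conjecture
\cite{V1} for projective bundles over abelian varieties, with hyperplanes in the
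fibres as boundary (see \S\ref{comments}). That conjecture was recently proved
for blowups of abelian surfaces \cite{Bl}, and a proof in general has just been
announced; it is quoted in \cite[Theorem 2.2]{Co}. The general conjecture gives
\eqref{main} outside an unspecified proper closed subset of the bundle.
Theorem~\ref{Thm1} goes beyond it by showing that the exceptional set is
\emph{linear} over $K(A)$, which is what allows one to argue by induction on
$V$, as with Schmidt's theorem. Our proofs use neither of these recent results.
Since Vojta's conjecture implies $abc$, the announced proof would make the last
assertion of Theorem~\ref{Thm3} unconditional.

\section{Proof of Theorem~\ref{Thm1}}

We regard a sequence of counterexamples as a single point over an ultrapower of
$K$, carrying a normalized height, as in the theory of globally valued fields
\cite{GVF}. The method of Vojta \cite{V2} and Faltings \cite{Fa} is then used
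three times: to compute global heights, to bound local heights, and to prove the
inequality for generic vectors. Schmidt's argument with exterior powers
\cite{Sch} produces the exceptional subspace, and a descent shows that it is
defined over $K(A)$.

\subsection{Small numbers}
Fix real numbers $h_j\to\infty$ and a nonprincipal ultrafilter on the indices
$j$. Limits, the symbol $o(h_j)$ and the words ``almost all'' refer to this
ultrafilter. Let $\K$ be the field of sequences $z=(z_j)$ of algebraic numbers
of bounded degree, modulo equality for almost all $j$. It is an algebraic
closure of the subfield $\sK$ of sequences in $K$. For a nonzero vector $z$ over
$\K$, or a finite subset of $\K^\times$, put $\h(z)=\lim h(z_j)/h_j$. If the
entries of $z$ lie in $\sK$ and $\h(1,z)<\infty$, put also
$$
\nu_v(z)=\lim\frac{\log\|z_j\|_v}{h_j},\qquad
\h^S(z)=\h(z)-\sum_{v\in S}\nu_v(z).
$$
The numbers $z$ with $\h(1,z)=0$ form an algebraically closed field
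$k\supset\barQ$. It is algebraic over $k_0=k\cap\sK$, because conjugates have
the same height.

Let $R\subset\K$ be generated over $k$ by finitely many elements of finite
height. Then $R$ is the function field of a $k$-variety $Y$, and the inclusion
$R\subset\K$ is a generic point $y\in Y(\K)$. The variety $Y$, together with any
finite amount of data on it, is defined by finitely many elements of $k$. Their
$j$-th terms define, for almost all $j$, a variety $Y_j/\barQ$ of the same
dimension, with a point $y_j$. We write $\tau_j$ for $1$ plus the largest height
of these terms, so $\tau_j=o(h_j)$.

If $Y$ is projective, Weil's construction attaches a real number $\h_\cN(y)$ to
each line bundle $\cN$ on $Y$. The error terms in that construction are
$O(\tau_j)$ and vanish in the limit. Thus $\h_\cN(y)$ is additive and functorial
in $\cN$. It is nonnegative for ample $\cN$, and so depends only on the
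numerical class of $\cN$.

We fix a symmetric very ample bundle $L$ on $A$, a basis
$\theta_0,\theta_1,\dots$ of its sections, and a point $a\in A(\sK)$ with
$\h_L(a)<\infty$. By the Mordell--Weil theorem,
\begin{equation}\label{MW}
a_j/\sqrt{h_j}\quad\hbox{converges in $A(K)\otimes\R$.}
\end{equation}

\subsection{The method of Vojta and Faltings}
Consider a power series in $m$ blocks of variables, and weights
$d_1,\dots,d_m$. Its \emph{index} is the least value of $\sum_i|\beta_i|/d_i$
over the exponents $(\beta_1,\dots,\beta_m)$ which occur in it. We use the
following form of Faltings' Product Theorem.

\begin{prop}[\cite{Fa}, \cite{E2}]\label{product}
Given $m,r$ and $\eta>0$ there is a constant $C$ with the following property.
Let $\Phi\ne0$ be a polynomial over a number field $K'$ in $m$ blocks of $r$
variables, of degree at most $d_i$ in the $i$-th block, where $d_i\ge Cd_{i+1}$.
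If $\Phi$ has index at least $\eta$ at $(w_1,\dots,w_m)\in\barQ^{rm}$, then some
$w_i$ is a zero of a polynomial $\Psi\ne0$ over $K'$ with $\deg\Psi\le C$ and
$d_ih(\Psi)\le C(d_1+h(\Phi))$.
\end{prop}

Let $R\supset k(a)$ be a field as above, of transcendence degree $r\ge1$ over
$k$, and fix integers $m\ge2$ and $\lambda\ge1$. Given indices $j_1,\dots,j_m$
and positive integers $s_1,\dots,s_m,d$, put
$$
\bY=Y_{j_1}\times\dots\times Y_{j_m},\qquad d_i=ds_i^2,\qquad
\psi_i^\pm=s_ip_i\pm s_{i+1}p_{i+1}.
$$
Here $p_i$ is the rational map to $A$ which $a$ defines on the $i$-th factor,
and $i$ is read modulo $m$. For finite sets $F_i\subset R^\times$, let
$[F_1,\dots,F_m]$ be the space of functions on $\bY$ spanned over $\barQ$ by the
products $M_1\cdots M_m$, where $M_i$ is a monomial of degree $d_i$ in the
elements of $F_i$, placed on the $i$-th factor. We abbreviate $[F,\dots,F]$ to
$[F]$.

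Now fix finite sets $F,G\subset R^\times$, and for each $v\in S$ a finite family
$\cC_v$ of $m$-tuples $(F_1,\dots,F_m)$. If $S\neq\emptyset$, we require $F$ and
all the $F_i$ to lie in $\sK$. Let $\gamma_\alpha$ run over the products
$$
\prod_{i=1}^m G_i^{s_i^2}\cdot(\theta_{l_i}\circ\psi_i^+)^\lambda ,
$$
where $G_i\in G$ is placed on the $i$-th factor. These are rational sections of
one line bundle, and their number does not depend on $\lambda$, $s_i$ or $d$. Let
$\cV$ be the space of families $(P_\alpha)$ such that
$$
P_\alpha\gamma_{\alpha'}^d=P_{\alpha'}\gamma_\alpha^d,\qquad P_\alpha\in[F],
\qquad P_\alpha\in\sum_{\cC_v}[F_1,\dots,F_m]\quad(v\in S).
$$
We call $\cV$ \emph{large} if there is $c_0>0$ such that, for all $j_i$ in some
member of the ultrafilter and all $s_i$, we have
$\dim\cV\ge c_0(d_1\cdots d_m)^r$ when $d$ is large enough.

\begin{lem}\label{method}
If $\cV$ is large, then
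$$
\h(G)+4\lambda\h_L(a)\le\h^S(F)+
\frac1m\sum_{v\in S}\max_{\cC_v}\sum_{i=1}^m\nu_v(F_i).
$$
\end{lem}

\begin{proof}
The letter $C$ denotes constants depending only on the data just fixed. Let
$u=(u_1,\dots,u_r)$ be a transcendence basis of $R/k$, and fix $\eta>0$. We
choose $j_1,\dots,j_m$ in a sufficiently small member of the ultrafilter, with
the ratios $h_{j_{i+1}}/h_{j_i}$ $(i<m)$ large. Next we take
$s_i=\lfloor(H_0/h_{j_i})^{1/2}\rfloor$ with $H_0$ large, and finally $d$ large.
Put $H=dH_0$, and write $o(H)$ for a quantity which these choices make smaller
than any prescribed multiple of $H$. Thus $d_ih_{j_i}=H+o(H)$ and
$\sum d_i\tau_{j_i}=o(H)$. At the point $\by=(y_{j_i})$, by \eqref{MW} and the
quadraticity of the N\'eron--Tate height,
\begin{equation}\label{lower}
d\cdot h\bigl((\gamma_\alpha(\by))_\alpha\bigr)
=mH\bigl(\h(G)+4\lambda\h_L(a)\bigr)+o(H).
\end{equation}

\emph{A family of small height.} Each of the spaces $[F]$ and $[F_1,\dots,F_m]$
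has a basis of at most $C\prod d_i^r$ monomials. Take as unknowns the
coefficients in all the required expressions for the $P_\alpha$; their number is
$D\le C\prod d_i^r$. The conditions on them are identities on $\bY$, so the
solutions form a subspace defined over a field $K'\supset K$ of degree at most
$C$.

The identities can be tested at those points of a dense open set where all the
coordinates $u$ are roots of unity. At such a point each element of $R$ in use,
being algebraic over $k(u)$, takes a value of height at most $C\tau_{j_i}$ on the
$i$-th factor. The value of $\psi_i^+$ has height at most
$C(s_i^2\tau_{j_i}+s_{i+1}^2\tau_{j_{i+1}})$. Hence our subspace is cut out by at
most $D$ equations of height $o(H)$, and has height $o(DH)$. By Siegel's lemma
\cite{BV} it has a basis over $K'$ whose heights add up to $o(DH)$. At least
$\dim\cV\ge D/C$ of the basis vectors give a nonzero family $(P_\alpha)$, so one
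of these has height $o(H)$. We fix it.

\emph{Nonvanishing.} Choose $\alpha_0$ with $\gamma_{\alpha_0}(\by)\ne0$. Then
$P=P_{\alpha_0}$ is not zero. The functions $u-u(y_{j_i})$ on the $m$ factors
are local coordinates at $\by$, and we claim that $P$ has index less than $\eta$
in them.

Take $q_0\in k[u]$, nonzero, such that $q_0F$ is integral over $k[u]$. Multiply
$P$ by $q_0^{d_i}$ on each factor, and let $\Phi$ be the norm of the result to
the field of rational functions in the $rm$ coordinates. This is a nonzero
polynomial over $K'$, of degree at most $Cd_i$ in the $i$-th block. Bounding the
conjugates of the elements of $q_0F$ on the unit polydisc at each place, we get
$h(\Phi)\le o(H)+C\sum d_i\tau_{j_i}=o(H)$. The quotient $\Phi/P$ is integral
over the polynomial ring, hence regular at $\by$. So the index of $P$ is at most
that of $\Phi$.

If the latter were at least $\eta$, then Proposition~\ref{product}, followed by
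a norm from $K'$ to $K$, would put some $u(y_{j_i})$ on a hypersurface over $K$
of bounded degree, whose height is an arbitrarily small multiple of $h_{j_i}$.
But for each degree there is $\delta>0$ such that, for almost all $j$, no
hypersurface over $K$ of that degree and of height at most $\delta h_j$ contains
$u(y_j)$. Otherwise $u$ would be algebraically dependent over $k$. This proves
the claim.

\emph{The product formula.} Let $\beta$ be an exponent attaining the index of
$P$, and let $\rho_\alpha$ be the Taylor coefficient of $P_\alpha$ at $\beta$. By
the minimality of $\beta$, the nonzero vector $(\rho_\alpha)$ is proportional to
$(\gamma_\alpha(\by)^d)$. Its height is therefore given by \eqref{lower}.

We work in a number field containing all the numbers involved. Let $z$ be an
element of $F$ or of one of the sets occurring in the $\cC_v$. On the $i$-th
factor, the series $z/z(y_{j_i})-1$ solves an implicit equation which is
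nonsingular at the origin, has bounded degree, and has height at most
$Ch_{j_i}$. By Eisenstein's estimate there are radii $r_{i,w}\le1$, with
$\sum_w\log(1/r_{i,w})\le Ch_{j_i}$, at which these finitely many series have
$w$-adic norm at most $1$. We use the Gauss norm at finite places and the sum of
the absolute values of the terms at infinite ones.

These norms are submultiplicative. So $|\rho_\alpha|_w$ is at most the largest
coefficient of our solution, times
$$
\prod_i\|F(y_{j_i})\|_w^{d_i}\,r_{i,w}^{-|\beta_i|},
$$
with a further factor $|2^{\sum d_i}D|_w$ at infinite places. For $w$ above
$v\in S$ we use the other expression of $P_\alpha$, which replaces $F$ by $F_i$
and takes the maximum over $\cC_v$. Since
$\sum|\beta_i|h_{j_i}\le2\eta H$, summation over $w$ gives
$$
h\bigl((\rho_\alpha)\bigr)\le mH\h^S(F)+H\sum_{v\in S}\max_{\cC_v}\sum_i\nu_v(F_i)
+C\eta H+o(H).
$$
Here $C$ does not depend on $\eta$, and comparison with \eqref{lower} proves the
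lemma.
\end{proof}

The proof applies equally to the image of $a$ in a quotient of $A_{\barQ}$,
since this image inherits \eqref{MW}.

\subsection{Global heights}
Let $X\subset A_k$ be the Zariski closure of $a$ over $k$.

\begin{lem}\label{morse}
Let $Y$ be smooth and projective of dimension $r\ge1$, and let $\pi:Y\to X$ be a
generically finite morphism with $\pi(y)=a$. Let $\cN$ be a line bundle on $Y$.
Then $\h_\cN(y)\ge0$ in each of the following cases:
\begin{enumerate}
\item[(a)] $X$ has finite stabilizer;
\item[(b)] $X$ is a translate of an abelian subvariety $B$, and $\pi_*\cN$ is an
ample divisor class.
\end{enumerate}
\end{lem}

\begin{proof}
We write line bundles additively. On $\bY$ put
$$
\cE=\sum_is_i^2\cN_i+\lambda\sum_i(\psi_i^-)^*L,
$$
where $\cN_i$ is $\cN$ on the $i$-th factor. It is enough to find $m$, $\lambda$
and $c_0>0$, independent of the $j_i$ and $s_i$, with
$h^0(d\cE)\ge c_0\prod d_i^r$ for large $d$. Indeed, write
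$\cN+4\lambda\pi^*L$ as the difference of two very ample bundles, with bases of
sections $F$ and $G$, viewed as functions. By the parallelogram law,
\begin{equation}\label{par}
\sum_i(\psi_i^-)^*L+\sum_i(\psi_i^+)^*L=4\sum_is_i^2p_i^*L .
\end{equation}
So for large $d$ each section $\varphi$ of $d\cE$ gives a family
$(\varphi\gamma_\alpha^d)$ in $[F]$. Lemma~\ref{method} with $S=\emptyset$ then
says that $\h_\cN(y)\ge0$.

Spread out $Y,\pi,\cN$ to a smooth projective family over a smooth irreducible
$\barQ$-variety $T$, so that almost all the $Y_j$ are fibres. Give $\cN$ a smooth
metric on this family, with curvature $\Theta$, and give $L$ a metric with
translation invariant curvature $\omega$. On a product of $m$ complex fibres,
when all $s_i=1$, the curvature of $\cE$ is the hermitian form
$$
Q_\lambda(\xi)=\sum_i\Theta(\xi_i)+\lambda\Delta(\xi),\qquad
\Delta(\xi)=\sum_i\omega(\pi_*\xi_i-\pi_*\xi_{i+1}).
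$$
For general $s_i$ it is $Q_\lambda(s_1\xi_1,\dots,s_m\xi_m)$. Let $I_\lambda$ be
the integral of $Q_\lambda^{rm}$ over the set where $Q_\lambda$ is nondegenerate
with at most one negative eigenvalue. Demailly's Morse inequality \cite{De} gives
$$
h^0(d\cE)\ge\Bigl(\frac{I_\lambda}{(rm)!}-o(1)\Bigr)\prod_id_i^r
\qquad(d\to\infty).
$$

The number $I_\lambda$ is a continuous function on $T(\C)^m$. The points generic
over $\barQ$ are dense in $T(\C)^m$, and by semicontinuity $h^0(d\cE)$ takes its
least value at each of them. It therefore suffices to make $I_\lambda$ positive
at one point $(t,\dots,t)$. We take $t$ generic, so that its fibre, still called
$Y$, satisfies (a) or (b).

In case (a), no nonzero invariant vector field is tangent to $X$. So for
$m=\dim A+1$ the tangent spaces at $m$ general points of $X$ have zero
intersection, and $\Delta$ is positive definite almost everywhere. By dominated
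convergence, $\lambda^{-rm}I_\lambda\to\int\Delta^{rm}>0$ as $\lambda\to\infty$.

In case (b), give $Y(\C)$ the probability measure proportional to
$\pi^*\omega^r$. Where $\pi$ is \'etale, regard $\Theta$ as a hermitian form on
the Lie algebra of $B$. Its expectation is the invariant form in the class
$\pi_*\cN/\deg\pi$, which is positive definite. Let $\bar\Theta_m$ be the mean of
$m$ independent copies of $\Theta$. The form $\Delta$ has rank at most $r(m-1)$
everywhere, and almost everywhere its kernel is the diagonal copy of the Lie
algebra. So dominated convergence shows that $\lambda^{-r(m-1)}I_\lambda$ tends
to a positive multiple of
\begin{equation}\label{expect}
{\mathbb E}\bigl(\det\bar\Theta_m\cdot
{\mathbf 1}\{\hbox{$\bar\Theta_m$ has at most one negative eigenvalue}\}\bigr).
\end{equation}

Choose a K\"ahler form $\Omega$ on $Y$ with $-\Omega\le\Theta\le\Omega$, so that
$|\det\bar\Theta_m|\le\det\bar\Omega_m$. The minors of $\Omega$ are integrable,
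because the exterior powers of $\Omega$ are smooth forms on $Y$. Expanding
$\bar\Omega_m^r$ and using independence, we get
${\mathbb E}\det\bar\Omega_m=\det{\mathbb E}\Omega+O(1/m)$. By the law of large
numbers, $\bar\Omega_m\to{\mathbb E}\Omega$ and
$\bar\Theta_m\to{\mathbb E}\Theta$ almost surely. Thus the $\det\bar\Omega_m$ are
uniformly integrable, and \eqref{expect} tends to $\det{\mathbb E}\Theta>0$. We
take $m$ large, and then $\lambda$ large.
\end{proof}

Let $\F$ be the algebraic closure of $k(a)$ in $\K$. Let $\Sigma$ be the group of
automorphisms of $\F$ which fix $\barQ(a)$ pointwise and map $k$ onto itself.

\begin{prop}\label{global}
\begin{enumerate}
\item $X$ is a translate of an abelian subvariety $B$.
\item For $Y,\pi$ as in Lemma~\ref{morse} and every line bundle $\cN$, we have
$\h_\cN(y)=\h_{\pi_*\cN}(a)/\deg\pi$.
\item We have $\h(\sigma z)=\h(z)$ for all $\sigma\in\Sigma$ and all nonzero
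vectors $z$ over $\F$. The fixed field of $\Sigma$ is $\barQ(a)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $B$ be the identity component of the stabilizer of $X$; it is defined over
$\barQ$. Let $\bar a$ be the image of $a$ in $A/B$. If $\dim X/B\ge1$, apply
Lemma~\ref{morse}(a) to a desingularization of $X/B$, with $-\cN$ the pullback
of an ample bundle on $A/B$. It shows that $\bar a$ has normalized height zero,
so that $\bar a$ is a $k$-point, a contradiction. This proves (1).

Put $\cN'=(\deg\pi)\cN-\pi^*\pi_*\cN$, so that $\pi_*\cN'=0$.
Lemma~\ref{morse}(b) applies to $e\cN'+\pi^*L$ for every $e\in\Z$. Hence
$\h_{\cN'}(y)=0$, which is (2).

The first assertion of (3) is trivial if $X$ is a point. Otherwise take a smooth
projective model $Y$ of $k(a,z)$ on which $a$ and $z$ are morphisms, and put
$\cN=z^*{\mathcal O}(1)$. The vector $\sigma z$ arises in the same way from
$Y^\sigma$ and $\cN^\sigma$, and $X^\sigma=X$. Every rational numerical class on
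$X$ is the restriction of one on $A_{\barQ}$, so it is fixed by $\sigma$. Now (2)
gives $\h(\sigma z)=\h(z)$.

Finally, $X$ is the fibre over $\bar a$, so it is defined over the subfield
$k_1=\barQ(\bar a)$ of $k$, and $k_1(X)=\barQ(a)$. The group $\Sigma$ contains
${\rm Gal}(\F/k(X))$, as well as an extension of each automorphism of $k/k_1$.
Its fixed field is therefore $k_1(X)$.
\end{proof}

\subsection{Local heights}
Put $g=\dim X$ and $\chi=h^0(X,L)$, and order the $\theta_l$ so that
$\theta_0(a)\ne0$. Let $F^{(e)}\subset\sK$ be the set of nonzero monomials of
degree at most $e$ in the affine coordinates $\theta_l(a)/\theta_0(a)$. Then
$\h(F^{(e)})=e\h_L(a)$. On $\prod X_{j_i}$, for $e\ge1$, consider the ample bundle
$$
\cE(e)=e\sum_is_i^2p_i^*L+\lambda\sum_i(\psi_i^-)^*L .
$$
Let $\Lambda$ be the matrix of the quadratic form $\sum_i(t_i-t_{i+1})^2$. By
Riemann--Roch,
\begin{equation}\label{RR}
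h^0(d\cE(e))=\chi^m\det(eI+\lambda\Lambda)^g\prod_id_i^g,
\end{equation}
and $\det(eI+\lambda\Lambda)\sim em^2\lambda^{m-1}$ as $\lambda\to\infty$. From
now on $G=\{1\}$. By \eqref{par}, for large $d$ a section $\varphi$ of $d\cE(e)$
gives a family $(\varphi\gamma_\alpha^d)$ in $[F^{(e+4\lambda)}]$.

The next statement is the theorem of Faltings with small coefficients allowed,
and the dimension count in its proof is his.

\begin{prop}\label{local}
Let $z\in\F^\times$. For every place $v$ of $K$ we have $\log|z_j|=o(h_j)$,
uniformly over the extensions $|\cdot|$ of $|\cdot|_v$ to $\barQ$.
\end{prop}

\begin{proof}
The element $z$ is algebraic over $k_0(a)$. The usual bounds for the roots of a
polynomial reduce us to $z\in k_0(a)$, and then to the case where $z$ is a
polynomial over $k_0$, of degree $b$ say, in the affine coordinates of $a$. We may
assume that $g\ge1$, and that $|\theta_0(a_j)|_v$ is the largest of the
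$|\theta_l(a_j)|_v$. Then $\nu_v(F^{(e)})=0$ and $\nu_v(z)\le0$.

Take $S=\{v\}$, $m=g+1$, $F=F^{(4\lambda+1)}$, and an integer $\kappa\ge1$. Let
$\cC_v$ consist of the $m$ tuples obtained from $(F,\dots,F)$ by replacing one
entry with $z^\kappa F^{(4\lambda+1-b\kappa)}$. The quotient of $[F]$ by the sum of
the corresponding spaces is a tensor product of $m$ quotients. Its dimension is at
most $(C\kappa\lambda^{g-1})^m\prod d_i^g$, with $C$ independent of $\lambda$. So
by \eqref{RR},
$$
\dim\cV\ge\bigl(\lambda^{g^2}-C'\kappa^m\lambda^{g^2-1}\bigr)\prod_id_i^g,
$$
and $\cV$ is large for suitable $\lambda$. Lemma~\ref{method} gives
$0\le\h_L(a)+\kappa\nu_v(z)/m$. As $\kappa$ is arbitrary, $\nu_v(z)=0$.
\end{proof}

\subsection{Generic vectors}

\begin{prop}\label{generic}
Let $n\ge2$, and let $x\in\sK^n$ have entries of finite height. Assume that no
nonzero homogeneous polynomial over $k(a)$ vanishes at $x$. For $v\in S$ let
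$\ell_{v,1},\dots,\ell_{v,n}$ be independent linear forms over $K(a)$. Then
$$
n\h^S(x)+\sum_{v\in S}\sum_{l=1}^n\nu_v(\ell_{v,l}(x))\ge0 .
$$
\end{prop}

\begin{proof}
The expression is invariant under scaling, so assume that $x_1=1$. The field
$R=k(a,x)$ has transcendence degree $r=g+n-1$. Write the inverses of the matrices
$\ell_v$ with a common denominator $z_0$, so that $z_0$ and all the numerators are
polynomials of degree at most $b$ in the affine coordinates of $a$.

Fix an integer $q\ge1$ and $\delta>0$. Let $F$ be the set of products of an
element of $F^{(4\lambda+1)}$ and a monomial of degree $q$ in $x$. Consider the
expressions $\varphi=\sum_I\varphi_Ix^I$, homogeneous of degree $qd_i$ in the
$i$-th copy of $x$, with $\varphi_I\in H^0(d\cE(1))$. For each $v\in S$ we can
rewrite
$$
\varphi=\prod_iz_{0,i}^{-qd_i}\sum_J\varphi_{v,J}\,\ell_v(x)^J,\qquad
\varphi_{v,J}\in H^0(d\cE(1+bq)),
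$$
where $z_{0,i}$ is $z_0$ on the $i$-th factor.

Call the exponent $J=(J_{il})$ \emph{balanced} if
$|\sum_iJ_{il}/(qd_i)-m/n|\le\delta m$ for every $l$. By Chebyshev's inequality,
the proportion of unbalanced exponents is at most $n/(\delta^2m)$. By \eqref{RR},
the ratio $h^0(d\cE(1+bq))/h^0(d\cE(1))$ tends to $(1+bq)^g$ as
$\lambda\to\infty$, and \emph{this limit does not depend on $m$}. So if we take
$m$ large and then $\lambda$ large, the conditions $\varphi_{v,J}=0$, for all
$v\in S$ and all unbalanced $J$, remove at most half of the dimension. This leaves
a space of $\varphi$ of dimension at least $c_0\prod d_i^r$.

For a balanced $J$ put $\beta_{il}=\lfloor J_{il}/d_i\rfloor$, so that
$0\le q-|\beta_i|\le n$ and
\begin{equation}\label{bal}
\Bigl|\sum_i\beta_{il}-\frac{mq}n\Bigr|\le\delta mq+m .
\end{equation}
For each of the finitely many arrays $\beta$ of nonnegative integers with these
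properties, put into $\cC_v$ the tuple
$$
F_i=z_0^{-q}F^{(4\lambda+1+bq)}\cdot\ell_v(x)^{\beta_i}\cdot
\{\hbox{monomials of degree $q-|\beta_i|$ in $\ell_v(x)$}\}.
$$
The families $(\varphi\gamma_\alpha^d)$ then lie in $\cV$, which is therefore
large. Lemma~\ref{method}, Proposition~\ref{local} and \eqref{bal} give
$$
0\le\h_L(a)+q\h^S(x)+\frac qn\sum_{v,l}\nu_v(\ell_{v,l}(x))+O(\delta q+1),
$$
where the implied constant depends only on $x$ and the forms. Divide by $q$, and
let $q\to\infty$ and $\delta\to0$.
\end{proof}

\subsection{Successive minima}
Suppose that $S$ contains the infinite places. For $v\in S$ take independent
linear forms $\ell_{v,1},\dots,\ell_{v,N}$ over $K(a)$ in $N$ variables, and real
weights $c_{v,l}$. For each $j$, replace $\|z\|_v$ at the places $v\in S$ by
$$
\max_l|\ell_{v,l}(a_j;z)|_v\,e^{-c_{v,l}h_j}.
$$
This defines a twisted height on $K^N$, as in \cite{ES}. It extends to
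$\barQ^N$ if the weights are distributed according to the local degrees. Dividing
by $h_j$ and passing to the limit, we get a function $\h_c$ on
$\K^N\setminus\{0\}$ which differs from $\h$ by a bounded amount.

By Proposition~\ref{local} we have $\nu_v(\det\ell_v)=0$. Hence Hadamard's
inequality and the product formula give
\begin{equation}\label{hadamard}
\h_c(e_1)+\dots+\h_c(e_N)\ge-\sum_{v,l}c_{v,l}
\end{equation}
for every basis of $\K^N$. By the adelic form of Minkowski's second theorem
\cite{BV}, equality holds for some basis in $\sK^N$. We call such a basis
\emph{minimal}, and order it so that the numbers $\mu_l=\h_c(e_l)$ are
nondecreasing. Replacing $e_l$ by $z$ in \eqref{hadamard}, we see that
\begin{equation}\label{involve}
\h_c(z)\ge\mu_l\quad\hbox{if $z\in\K^N$ has a nonzero coefficient on $e_l$.}
\end{equation}

An exterior power carries the exterior products $\ell_{v,I}$ of the forms, with
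weights $c_{v,I}=\sum_{l\in I}c_{v,l}$. The exterior products $e_I$ satisfy
$\h_c(e_I)\le\sum_{l\in I}\mu_l$. By \eqref{hadamard} these are equalities, and
the $e_I$ form a minimal basis.

\begin{prop}\label{gap}
If $\mu_p<\mu_{p+1}$, then the span of $e_1,\dots,e_p$ is defined over $K(a)$.
\end{prop}

\begin{proof}
Let $w$ be $e_1\wedge\dots\wedge e_p$, scaled so that one coordinate is $1$. We
first show that its coordinates lie in $\F$.

Let $f_1,\dots,f_M$ be the minimal basis of the $(N-p)$-th exterior power, with
twisted heights $\mu'_1\le\dots\le\mu'_M$. Then
$f_M=e_{p+1}\wedge\dots\wedge e_N$ and $\mu'_{M-1}<\mu'_M$. The other $f_l$ span
the hyperplane $\Pi=\{f:f\wedge w=0\}$. Fix a place $v_0\notin S$. After scaling
the $f_l$, we may assume that their twisted norms are bounded at the places of
$S$, that their norms are at most $1$ outside $S\cup\{v_0\}$, and that
$\nu_{v_0}(f_l)\le\mu'_l$.

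We now follow the proof of Davenport's lemma (see \cite{Sch}). Apply Gaussian
elimination, always pivoting on a $v_0$-adically largest coordinate. After a
permutation of the coordinates it yields vectors
$b_l\in f_l+\sum_{i<l}\sK f_i$ with $\nu_{v_0}(b_l)\le\mu'_l$, whose first $l-1$
coordinates vanish. By strong approximation, applied for $i=l-1,\dots,1$ in turn,
there are vectors $f'_l=f_l+\sum_{i<l}t_{li}f_i$ with two properties. First,
$f'_l$ is a combination of $b_1,\dots,b_l$ with $v_0$-integral coefficients.
Second, the $t_{li}$ are bounded at the infinite places and integral at the finite
places other than $v_0$.

Fix $\delta>0$. There are sequences $\xi_1,\dots,\xi_{M-1}$ of rational integers
in $[1,e^{\delta h_j}]$ which are algebraically independent over $k_0(a,f')$,
hence over $k(a,f')$. To see this, consider polynomials over $K$ in the $\xi_l$
and the coordinates of $a$ and $f'$. For each $t$ there is $\delta_t>0$ such that,
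for large $j$, at most $e^{\delta h_j/2}$ of them have degree at most $t$ and
coefficients of height at most $\delta_th_j$. Once $a_j$ and $f'_j$ are
substituted, each of these is either zero or vanishes on a proportion
$O(te^{-\delta h_j})$ of the possible $\xi$. So the nonzero ones can be avoided for
all $t\le t_j$, if $t_j\to\infty$ slowly enough.

Put $x=\sum_{l<M}\xi_lf'_l$. Then $\h^{S\cup\{v_0\}}(x)\le0$, and
$\nu_v(\ell_{v,I}(x))\le c_{v,I}+\delta$ for $v\in S$. At $v_0$ we have
$\nu_{v_0}(x_i)\le\mu'_i$ for $i<M$, and $\nu_{v_0}(x_M)\le\mu'_{M-1}$. Take the
coordinates as linear forms at $v_0$. The expression in
Proposition~\ref{generic}, for the set $S\cup\{v_0\}$, is then at most
$$
\sum_{v,I}c_{v,I}+\sum_{i<M}\mu'_i+\mu'_{M-1}+M|S|\delta
=\mu'_{M-1}-\mu'_M+M|S|\delta .
$$
This is negative for small $\delta$. So some nonzero form over $k(a)$ vanishes at
$x$. By the choice of $\xi$ it vanishes on $\Pi$, and the equation of $\Pi$ is one
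of its factors. Thus $w$ has coordinates in $\F$.

By Proposition~\ref{local}, a nonzero vector $z$ over $\F$ in the $p$-th exterior
power satisfies
$$
\h_c(z)=\h(z)-\sum_{v\in S}\min\{c_{v,I}:\ell_{v,I}(z)\ne0\}.
$$
An element $\sigma\in\Sigma$ fixes the forms, so Proposition~\ref{global} gives
$\h_c(\sigma w)=\h_c(w)=\mu_1+\dots+\mu_p$. Every $e_I$ with
$I\ne\{1,\dots,p\}$ has larger twisted height, so $\sigma w=w$ by
\eqref{involve}. Hence the coordinates of $w$ lie in $\barQ(a)\cap\sK$. This field
is $K(a)$, since $\sK$ and $\barQ$ are linearly disjoint over $K$.
\end{proof}

\subsection{Conclusion}
We may add the infinite places to $S$, using coordinate forms there, since this
can only decrease the left side of \eqref{main}. Suppose that
Theorem~\ref{Thm1} fails for some $\epsilon$. There are only countably many
proper closed subsets of $A$ and proper subspaces of $V$. So there are pairs
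$(a_j,x_j)$ violating \eqref{main} which avoid each of them for all large $j$. Put
$h_j=h(a_j)+h(x_j)$; this tends to infinity by Northcott's theorem.

We obtain a point $a$ with $K(a)=K(A)$, and a vector $x\in V\otimes\sK$ lying in
no proper subspace of $V$ defined over $K(a)$. Scale $x$ so that one coordinate
is $1$. Put $c_{v,l}=\nu_v(\ell_{v,l}(x))$ for $l\le n$, and $\mu=\h^S(x)$. The
failure of \eqref{main} reads
\begin{equation}\label{fail}
n\mu+\sum_{v\in S}\sum_{l\le n}c_{v,l}\le\h(V)-\epsilon ,
\end{equation}
where $\h(V)$ is the normalized height of the Pl\"ucker vector.

At each $v\in S$, complete the forms by a fixed system of $N-n$ equations for
$V$, and give these the weight $-T$. Then $\h_c(x)=\mu$, whatever $T$ is. If
$z\in\sK^N$ is not in $V\otimes\sK$, we apply the product formula to the value of
an equation which does not vanish at $z$. This gives $\h_c(z)\ge T-C$, with $C$
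independent of $z$ and $T$. Fix $T>\max(0,C+\mu)$.

Take a minimal basis, and let $p$ be the number of indices with $\mu_l\le\mu$. Then
$e_1,\dots,e_p$ lie in $V\otimes\sK$, and their span contains $x$ by
\eqref{involve}. If $p=n$, then $w=e_1\wedge\dots\wedge e_n$ is a Pl\"ucker vector
of $V$. By Proposition~\ref{local}, $\nu_v(w)$ equals
$\nu_v(\det(\ell_{v,l}(e_i))_{l,i\le n})$. Hadamard's inequality then gives
$\h(V)\le n\mu+\sum_{v}\sum_{l\le n}c_{v,l}$, against \eqref{fail}.

So $1\le p<n$ and $\mu_p<\mu_{p+1}$. By Proposition~\ref{gap}, $x$ lies in a proper
subspace of $V$ defined over $K(a)$. This contradiction proves the theorem.
\qed

\section{Proof of Theorem~\ref{Thm2}}

(1) Suppose that the inequality fails for infinitely many $P$, with $p/q$ in
lowest terms. Since $p/q\ne f(P)$, the number $q$ is at most the denominator of
$f(P)$. So $h(p,q)\ll h(P)$. Apply Theorem~\ref{Thm1} to $V=\Q(E)^2$,
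$S=\{\infty\}$ and the forms $X_1-fX_2$, $X_2$, with a smaller $\epsilon$. It puts
infinitely many of the vectors $(p,q)$ on one exceptional line. That is,
$p/q=f_1(P)$ for some $f_1\in\Q(E)$ different from $f$. But then
$0<|(f-f_1)(P)|<e^{-\epsilon h(P)}$, which contradicts the case $n=1$ of the
theorem.

It follows that the partial quotients of $f(P)$ after the initial one are at most
$e^{\epsilon h(P)}$. The logarithm of the denominator of $f(P)$ is
$h(f(P))-\log^+|f(P)|\gg h(P)$. So the length of the continued fraction is
$\gg1/\epsilon$ for all but finitely many $P$.

(2) We may assume that $S$ contains the infinite places. Suppose that there are
infinitely many such $P$. For each of them write $B_P^2=u_1+\dots+u_n$ as a sum of
$S$-units with no vanishing subsum; we may assume that $n\le t^2$ is constant.
Evertse's theorem \cite[Theorem 2]{E1} gives
$$
\sum_{v\in S}\log|u_1+\dots+u_n|_v\ge\tfrac12h(u_1,\dots,u_n)-O(1).
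$$
Hence the vector $z=(U_P,u_1,\dots,u_n)$ has height $O(h(P))$. It lies in $V(P)$,
where $V\subset K(E)^{n+1}$ is given by $X_0=x\cdot(X_1+\dots+X_n)$.

Let $W\subset V$ be a subspace of least dimension $n'$ such that $z\in W(P)$ for
infinitely many $P$. Some $n'$ of the forms $X_1,\dots,X_n$ are independent on
$W$, and we use them at every place of $S$. As the $u_i$ are $S$-units and $U_P$ is
an integer, the left side of \eqref{main} equals $-n'h(z)$. By the minimality of
$W$, Theorem~\ref{Thm1} now gives $h(W(P))=o(h(P))$ along these points.

The map from $E$ to the Grassmannian defined by $W$ is therefore constant, and $W$
has a basis in $K^{n+1}$. Since the function $x$ is not constant, $X_1+\dots+X_n$
vanishes on $W$. This is absurd, because $B_P\ne0$. \qed

\section{Proof of Theorem~\ref{Thm3}}

Let $\hat h$ be the canonical height. We need the estimate
\begin{equation}\label{gcd}
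\log\gcd(B_{R_1},B_{R_2})\le\epsilon\bigl(\hat h(R_1)+\hat h(R_2)\bigr)
+O_\epsilon(1)
\end{equation}
for independent points $R_1,R_2\in E(\Q)$. Estimates of this kind were
conjectured by Silverman \cite{Si2} and are the subject of \cite{Bl}. We indicate
how \eqref{gcd} follows from Proposition~\ref{global}.

A sequence of counterexamples $a_j=(R_1,R_2)$, with $h_j=h(a_j)\to\infty$, defines
a point $a$ of $A=E^2$. Its closure $X$ is a translate of a nonzero abelian
subvariety. It is not a curve through the origin, because independent points of
$E(\Q)$ remain independent over ${\rm End}(E_{\barQ})$. Let $z$ be a basis of the
sections of $L$ which vanish at the origin. These have no common zero of
codimension one in $X$, so $\h(z(a))=\h_L(a)$ by Proposition~\ref{global}(2). On
the other hand
$$
h(z(a_j))\le h_L(a_j)-\log\gcd(B_{R_1},B_{R_2})+O(1).
$$
So the logarithm of the gcd is $o(h_j)$, a contradiction. This proves \eqref{gcd}.

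The points whose denominator $B$ is divisible by a given prime power form,
together with the origin, a subgroup of $E(\Q)$. Hence $\gcd(B_{R_1},B_{R_2})$
depends only on the lattice generated by $R_1$ and $R_2$. For $0\le m<n$, the
points $nP+Q$ and $mP+Q$ generate a sublattice of index $n-m$ in $\Z P+\Z Q$. A
reduced basis of it satisfies
$$
1\ll\hat h(R_1)\le\hat h(R_2),\qquad\hat h(R_1)\hat h(R_2)\ll n^2 .
$$
The number $\log\gcd(B_n,B_m)$ is at most $\log B_{R_1}\ll\hat h(R_1)$. By
\eqref{gcd} it is also at most $2\epsilon\hat h(R_2)+O_\epsilon(1)$. The geometric
mean of the two bounds gives
$$
\log\gcd(B_n,B_m)\ll\sqrt\epsilon\,n+O_\epsilon(\sqrt n).
$$
Summing over $m<n$, we obtain the estimate of the theorem.

In particular, the primes dividing both $B_n$ and an earlier term have product
$e^{o(n^2)}$. The $abc$ conjecture implies that the product of all the primes
dividing $B_n$ is $B_n^{1-o(1)}$, by \cite{vF}. This gives the last assertion. \qed

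\section{Comments}\label{comments}

Exceptional subspaces do occur in Theorem~\ref{Thm1}, and they need not be defined
over $K$. The line $X_1=fX_2$ in the proof of Theorem~\ref{Thm2} is an example.
They occur even when $S$ is empty. Indeed, if $V$ is not constant and contains a
nonzero constant vector, then on an elliptic curve this vector violates
\eqref{main} for small $\epsilon$ and large $h(a)$. As with the theorems of Schmidt
and Faltings, the proof is not effective.

To recover Vojta's conjecture for a projective bundle over $A$, twist the
underlying vector bundle, of rank $n$, so that it becomes a subbundle of a trivial
one. Let $V$ be its generic fibre and $Y$ the variety of its lines. By the Euler
sequence, the canonical class of $Y$ has height $-nh(x)+h(V(a))+O(1)$. An ample
height on $Y$ is comparable to $h(x)+h(a)$.

Let $D$ be a simple normal crossings divisor on $Y$, each component of which is
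either pulled back from $A$ or meets the generic fibre in a hyperplane. By the case
$n=1$ of Theorem~\ref{Thm1}, outside a proper closed subset of $A$ the components
of the first kind contribute $O(\epsilon h(a))$ to the proximity function
$m_S(D,\cdot)$. For the same reason the nonzero minors formed from the equations
of the hyperplanes have size $e^{O(\epsilon h(a))}$ at each $v\in S$. The
hyperplanes are in general position. So, up to such an error, $m_S(D,\cdot)$ is
bounded by minus the left side of \eqref{main}, for one of finitely many systems of
forms. Theorem~\ref{Thm1} thus gives
$$
m_S(D,\cdot)+h_{K_Y}\le\epsilon\bigl(h(x)+h(a)\bigr)
$$
outside the preimage of a proper closed subset of $A$ and finitely many
subvarieties which are linear in the generic fibre. This covers, for instance,
geometrically ruled surfaces over elliptic curves with a boundary made of sections
and fibres.

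\end{document}
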